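\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[hmargin=1.2in,vmargin=1.2in]{geometry}

\title[Optimal additive bases via local expansions]{Asymptotically optimal additive bases via local expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\E{\mathbb{E}}
\def\Pin{{P_{\infty}}}
\def\bv{{\bf v}}

\begin{document}

\begin{abstract}
The postage stamp problem asks for the smallest set of integers whose sums of at most $h$ terms cover the interval $[0,n]$. For large $h$ and much larger $n$, counting shows that about $(h/e)n^{1/h}$ elements are needed, and earlier constructions use more by a constant factor. In this paper, we prove that the constant $h/e$ is asymptotically correct as $h\to\infty$. The same holds for thin bases of the set of all non-negative integers. The construction combines truncated local expansions at a rational place with a random choice whose size depends only on $h$. It also gives circulant graphs of diameter $h$ within a factor $O(h\log h)$ of the counting bound, and linear codes of covering radius $h$ and density $O(h\log h)$ over any fixed finite field. The previous losses in these two problems were exponential in $h$.
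\end{abstract}

\maketitle

\section{Introduction}
Economical additive bases have been studied since the work of Rohrbach, Raikov and St\"ohr in 1937 \cite{Ra37,Ro37,St37}; see \cite[Problem C12]{Gu04} and \cite{Na12}. A set is a basis of order $h$ for a given range if every element of the range is a sum of at most $h$ of its members. The order of magnitude of the smallest basis is classical, but the leading constant has remained open, even up to a factor $1+o(1)$ for large $h$. Our aim is to determine this constant asymptotically, using a technique that resembles a construction of locally repairable codes \cite{MX19}.

\subsection{Additive bases and some bounds}\label{subsec:1.1}
Let $F_h(n)$ be the least size of a set $A\subseteq\N=\{0,1,2,\dots\}$ such that every integer in $[0,n]$ is a sum of at most $h$ elements of $A$, with repetitions allowed. A set of $k$ elements has at most $\binom{k+h}{h}\le (k+h)^h/h!$ such sums. Hence
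\begin{equation}\label{eq:count}
F_h(n)\ge (h!\,n)^{1/h}-h .
\end{equation}
For $A\subseteq\N$, put $A(x)=|A\cap[0,x]|$ and define
$$\beta_h=\inf_A\ \limsup_{x\to\infty}\frac{A(x)}{x^{1/h}},$$
where $A$ runs over all bases of order $h$ for $\N$. A basis for which this upper limit is finite is called thin. Since $A(n)\ge F_h(n)$, we have
\begin{equation}\label{eq:count2}
\beta_h\ge (h!)^{1/h}\ge h/e .
\end{equation}

Two other problems have the same shape. A circulant graph is a Cayley graph of a finite cyclic group. Let $CC(d,h)$ be the largest order of an undirected circulant graph of degree at most $d$ and diameter at most $h$, and let $DC(d,h)$ be the same quantity for directed graphs. Both are at most $\binom{d+h}{h}$, which is asymptotic to $d^h/h!$ as $d\to\infty$.

A linear code of length $n$ and redundancy $r$ over $\F_q$ has covering radius at most $h$ if every vector of $\F_q^r$ is a linear combination of at most $h$ columns of its parity-check matrix. Its density with respect to this radius is
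$$q^{-r}\sum_{i=0}^h\binom ni(q-1)^i\ge 1 .$$
Let $\mu_q(n,h)$ be the least density of such a code of length $n$.

Throughout the paper, $h$ is fixed first and the other parameter then tends to infinity. The symbols $o(1)$ and $\sim$ refer to this second limit. We write $\epsilon_h$ for a quantity which tends to $0$ as $h\to\infty$. It may change from line to line, and may depend on parameters fixed before $h$, such as $q$.

\subsection{Known results}
Digit expansions give $F_h(n)\le (1+o(1))\,h\,n^{1/h}$, which exceeds \eqref{eq:count} by a factor close to $e$. Mrose \cite{Mr79} improved the constant. More recently, Faust and Tait \cite{FT25} used the bases of cyclic groups due to Jia and Shen \cite{JS17} to show that
\begin{equation}\label{eq:FT}
F_h(n)\le \Big(\frac{\sqrt3}{2}+\epsilon_h\Big)\,h\,n^{1/h}
\end{equation}
for large $n$. Thin bases were constructed by Raikov \cite{Ra37}, St\"ohr \cite{St37}, Cassels \cite{Ca57} and Blomer \cite{Bl03}, among others. To our knowledge, every earlier construction for either problem stays a constant factor above $h/e$.

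For circulant graphs, Bevan, Erskine and Lewis \cite{BEL17} obtained orders of the form $(cd/h)^h$ with constants $c<1.3$, in both the directed and the undirected case. The counting bound corresponds to $c=e$.

For covering codes which need not be linear, Krivelevich, Sudakov and Vu \cite{KSV03} achieved density $O(h\log h)$. For linear codes, the bounds known to us are exponential in $h$. In the binary case, direct sums of Hamming codes give $\liminf_n\mu_2(n,h)\le h^h/h!$, and the growth of this lower limit is the subject of Problem 40 in Green's list \cite{Gr}.

Two methods underlie these results, and each has a shortcoming. Algebraic constructions divide the set into parts and prescribe how many summands come from each part. This discards all but an exponentially small fraction of the $h$-fold sums. Random sets, as in \cite{ET90}, use all of the sums, but they pay a factor $\log n$ in a union bound and so miss the right order of magnitude.

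\subsection{Our results and comparison}
Our construction resembles the parity-check matrices of Ma and Xing \cite{MX19}, which build on \cite{XNL99}. These matrices have two layers. The lower layer contains truncated local expansions, at one rational place, of functions with a single further pole. Comparing zeros with poles shows that columns with few distinct poles are independent. One pole may serve two columns through a scalar multiple, and the upper layer controls how such columns interact.

Our design is similar, in genus zero, but lets each pole serve a whole progression of scalar multiples. Then the columns of \emph{any} $h$ poles generate the lower layer. The upper layer only has to select $h$ poles. It can be chosen at random in a group whose size depends on $h$ alone, so the union bound no longer involves $n$. Our main results are the following.

\begin{theorem}\label{thm:1.1}
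We have
$$1\le \liminf_{n\to\infty}\frac{F_h(n)^h}{h!\,n}\le \limsup_{n\to\infty}\frac{F_h(n)^h}{h!\,n}\le (e+\epsilon_h)\,h\ln h .$$
\end{theorem}

\begin{cor}\label{cor:1.2}
If $h$ is large and $n$ is large in terms of $h$, then
$$F_h(n)=\Big(1+O\Big(\frac{\ln h}{h}\Big)\Big)\frac he\, n^{1/h}.$$
The same estimate holds for the least size of a basis of order $h$ for $\Z/n\Z$.
\end{cor}

\begin{proof}
Take $h$-th roots in Theorem \ref{thm:1.1} and apply Stirling's formula. A basis for $[0,n]$ reduces to a basis for $\Z/n\Z$, and the argument for \eqref{eq:count} also applies to $\Z/n\Z$.
\end{proof}

Thus the constant $\sqrt3/2=0.866\ldots$ in \eqref{eq:FT} is replaced by $1/e=0.367\ldots$, which is best possible. A local expansion can be truncated at any order, so a single set can serve with several different numbers of summands. This allows us to reach the same constant at all scales at once.

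\begin{theorem}\label{thm:1.3}
We have $\beta_h=(1+\epsilon_h)\,h/e$.
\end{theorem}

For circulant graphs and linear covering codes, the exponential loss becomes a factor of order $h\ln h$.

\begin{theorem}\label{thm:1.4}
We have
$$\liminf_{d\to\infty}\frac{h!\,DC(d,h)}{d^h}\ge\frac{1}{(1+\epsilon_h)h\ln h},\qquad
\liminf_{d\to\infty}\frac{h!\,CC(d,h)}{d^h}\ge\frac{1}{(2+\epsilon_h)h\ln h}.$$
\end{theorem}

\begin{theorem}\label{thm:1.5}
For every fixed prime power $q$,
\begin{align*}
\liminf_{n\to\infty}\mu_q(n,h)&\le(1+\epsilon_h)(q-1)\,h\ln h,\\
\limsup_{n\to\infty}\mu_q(n,h)&\le(1+\epsilon_h)\,q(q-1)\,h\ln h .
\end{align*}
\end{theorem}

Theorem \ref{thm:1.4} shows that the constant $c$ above tends to its largest possible value $e$. Theorem \ref{thm:1.5} shows that linear codes attain the order of density obtained in \cite{KSV03} for unrestricted codes. We do not remove the factor $h\ln h$. In particular, we do not decide Green's question whether $\liminf_n\mu_2(n,h)$ tends to infinity with $h$. We also claim no improvement for small $h$.

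Several other ingredients have precedents. Over a finite field, our two-layer matrix is an instance of Davydov's $q^m$-concatenating constructions \cite{Da90,DGMP11}. Products of nearly equal coprime moduli with one small extra factor appear in \cite{BEL17}. The passage from cyclic groups to intervals follows the approach of \cite{FT25}, and the use of a sliding window of coprime moduli goes back to Cassels \cite{Ca57}. Covering by random translates is a standard argument; see \cite{Rog57}. What we add is an upper layer of nearly optimal size, the transfer of the lower layer to cyclic groups in Lemma \ref{lem:3.2}, and the nested construction of Section \ref{sec:4}.

\subsection{Organization}
Section \ref{sec:2} collects the facts on local expansions and primes that we need, and introduces seeds. In Section \ref{sec:3}, we construct the two layers and prove Theorems \ref{thm:1.1}, \ref{thm:1.4} and \ref{thm:1.5}. In Section \ref{sec:4}, we extend the construction to infinite bases and prove Theorem \ref{thm:1.3}.

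\section{Preliminaries}\label{sec:2}

We write $[t]=\{1,\dots,t\}$. For integer and real vectors, $\|\cdot\|$ is the maximum norm, and for matrices it is the corresponding operator norm.

\subsection{Local expansion}
Let $K$ be a field and let $\Pin$ be the infinite place of $K(x)$, with local parameter $\pi=1/x$. For distinct $\alpha_1,\dots,\alpha_t\in K$, the function $f_i=1/(x-\alpha_i)$ has a single pole, and its local expansion at $\Pin$ is
$$f_i=\sum_{j\ge1}\alpha_i^{j-1}\pi^j .$$
Let $\bv_i^{(k)}=(1,\alpha_i,\dots,\alpha_i^{k-1})^T$ be the column of its first $k$ coefficients. The following is the genus zero case of the argument in \cite[Section 3]{MX19}.

\begin{lemma}\label{lem:2.1}
For every $k$-subset $I\subseteq[t]$, the matrix $V_I$ with columns $\bv_i^{(k)}$, $i\in I$, is invertible.
\end{lemma}

\begin{proof}
Suppose that $\sum_{i\in I}\lambda_i\bv_i^{(k)}=0$. Then $\sum_{i\in I}\lambda_if_i$ vanishes to order at least $k+1$ at $\Pin$ and has at most $k$ poles. So it is zero, and its residues $\lambda_i$ are zero.
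\end{proof}

Of course, $V_I$ is a Vandermonde matrix. If $K=\mathbb{Q}$ and $\alpha_i=i$, then $\det V_I$ divides
\begin{equation}\label{eq:D}
D=\prod_{1\le i<j\le t}(j-i).
\end{equation}
In this case the matrix $DV_I^{-1}$ has integer entries.

\subsection{Primes}\label{subsec:primes}
Fix $h$ and $D$. For real $y>0$, let $p_1(y)<\dots<p_h(y)$ be the $h$ smallest primes which exceed $y$ and are congruent to $1$ modulo $D$. The prime number theorem for arithmetic progressions \cite{Dav00} gives $p_j(y)\sim y$ as $y\to\infty$. We also use Bertrand's postulate: for every real $y\ge1$, there is a prime in $(y,2y]$.

\subsection{Multipliers and seeds}
We consider finite abelian groups together with a group $U$ of multipliers, in one of three settings:
\begin{itemize}
\item[(a)] $U=\{1\}$, and the groups are arbitrary;
\item[(b)] $U=\{\pm1\}$, and the groups have odd order;
\item[(c)] $U=\F_q^*$, and the groups are vector spaces over $\F_q$.
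\end{itemize}
Put $u=|U|$. In each setting, every element of $U$, and every difference of two distinct elements of $U$, acts as an automorphism.

A sequence $g_1,\dots,g_t$ in a group $G$ is a \emph{$k$-seed} if every element of $G$ has the form $\sum_{i\in I}u_ig_i$, where $I\subseteq[t]$, $|I|=k$ and $u_i\in U$. Subsets $B_1,\dots,B_t$ of a group $H$ are \emph{$k$-spanning} if $uB_i=B_i$ for all multipliers $u$ and all $i$, and $\sum_{i\in I}B_i=H$ for every $k$-subset $I\subseteq[t]$.

\section{The asymptotic bound for finite bases}\label{sec:3}

Given $g_1,\dots,g_t\in G$ and $B_1,\dots,B_t\subseteq H$, consider the array
\begin{equation}\label{eq:array}
\left(\begin{array}{c|c|c|c}
g_1\ \cdots\ g_1& g_2\ \cdots\ g_2&\cdots& g_t\ \cdots\ g_t\\ \hline
B_1&B_2&\cdots&B_t
\end{array}\right),
\end{equation}
in which the lower part of the $i$-th block lists the elements of $B_i$. Its set of columns is $C=\bigcup_i\{g_i\}\times B_i\subseteq G\times H$.

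\begin{lemma}\label{lem:3.1}
Suppose that $g_1,\dots,g_t$ is a $k$-seed and that $B_1,\dots,B_t$ are $k$-spanning. Then every element of $G\times H$ is a combination of $k$ elements of $C$ with coefficients in $U$.
\end{lemma}

\begin{proof}
Let $(g,b)\in G\times H$. First write $g=\sum_{i\in I}u_ig_i$ with $|I|=k$. Then write $b=\sum_{i\in I}b_i$ with $b_i\in B_i$. We obtain $(g,b)=\sum_{i\in I}u_i\,(g_i,u_i^{-1}b_i)$.
\end{proof}

We first construct the lower layer. By Lemma \ref{lem:2.1}, the lines spanned by the $\bv_i^{(k)}$ are $k$-spanning in $K^k$ for any finite field $K$ with at least $t$ elements. To obtain a cyclic group instead, we reduce each coefficient of the local expansion modulo a different prime. The next lemma shows that this costs almost nothing. Take $\alpha_i=i$, let $D$ be as in \eqref{eq:D}, and put
$$c=\frac12\max_{\emptyset\ne I\subseteq[t]}\|V_I^{-1}\|\,\|V_I\| .$$

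\begin{lemma}\label{lem:3.2}
Let $I\subseteq[t]$ have $k\ge1$ elements, let $y>0$, and let $p_1,\dots,p_k$ be positive integers congruent to $1$ modulo $D$. For any integers $a_1,\dots,a_k$, the system
$$\sum_{i\in I}\xi_i\,i^{\,j-1}\equiv a_j\pmod{p_j},\qquad 1\le j\le k,$$
has an integer solution with $|\xi_i|\le y/2+c\max_j|p_j-y|$ for all $i\in I$.
\end{lemma}

\begin{proof}
Write $V=V_I$ and $\Delta=\mathrm{diag}(p_1,\dots,p_k)$, and let $\mathbf 1$ be the identity matrix. Each $p_j$ is coprime to $D$, so we may assume that every $a_j$ is divisible by $D$. Then $\xi^0=V^{-1}a$ is an integer vector, where $a=(a_1,\dots,a_k)^T$.

The matrix
$$T=V^{-1}\Delta V=\mathbf 1+V^{-1}(\Delta-\mathbf 1)V$$
is invertible over $\mathbb{Q}$. It has integer entries, because $D$ divides every entry of $\Delta-\mathbf 1$. Write $T^{-1}\xi^0=w+\theta$ with $w\in\Z^k$ and $\|\theta\|\le1/2$, and put
$$\xi=\xi^0-Tw=T\theta .$$
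Then $\xi$ is an integer vector and $V\xi=a-\Delta Vw$, so $\xi$ solves the system. Finally,
$$\xi=y\theta+V^{-1}(\Delta-y\mathbf 1)V\theta,$$
which gives the bound.
\end{proof}

\begin{prop}\label{prop:3.3}
Fix $t\ge h$, and let $p_j=p_j(y)$ be the primes of Section \ref{subsec:primes}. For large $y$, there are subsets $B_1(y),\dots,B_t(y)$ of $\prod_{j=1}^h\Z/p_j\Z$ with the following properties:
\begin{itemize}
\item[(i)] $B_i(y)=-B_i(y)$ and $|B_i(y)|\le(1+o(1))y$;
\item[(ii)] for every $1\le k\le h$, their projections to $\prod_{j=1}^k\Z/p_j\Z$ are $k$-spanning in settings {\rm(a)} and {\rm(b)}.
\end{itemize}
\end{prop}

\begin{proof}
Let $B_i(y)$ consist of the images of $\xi\bv_i^{(h)}$, where $\xi\in\Z$ and $|\xi|\le y/2+c(p_h-y)$. Item (i) holds because $p_h\sim y$. The first $k$ coordinates of $\bv_i^{(h)}$ form $\bv_i^{(k)}$, so item (ii) is Lemma \ref{lem:3.2}.
\end{proof}

We now turn to the upper layer.

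\begin{lemma}\label{lem:3.4}
Let $|G|=N$, let $2\le k\le t$ and $0<\eta<1$, and put $\lambda=\binom tk u^{k-1}/N$. Choose $g_1,\dots,g_t\in G$ independently and uniformly. The probability that they do not form a $k$-seed is at most
\begin{equation}\label{eq:fail}
\frac{\lambda k}{2\eta\,(t-k+1)}+Ne^{-(1-\eta)\lambda}.
\end{equation}
\end{lemma}

\begin{proof}
For $0\le j\le t$, consider the $b_j=\binom j{k-1}u^{k-1}$ expressions $\sum_{i\in I}u_ig_i$ with $I\subseteq[j]$, $|I|=k-1$ and $u_i\in U$. Let $S_j$ be the set of their values, and put
$$X=\frac1N\sum_{j=1}^t|S_{j-1}| .$$
Since $\sum_{j=1}^t\binom{j-1}{k-1}=\binom tk$, we have $\sum_{j=1}^tb_{j-1}=\lambda N$. In particular, $X\le\lambda$.

We first show that $X$ is usually close to $\lambda$. In the difference of two distinct expressions, some $g_i$ has a coefficient which acts as an automorphism. So the two expressions take the same value with probability $1/N$. The number $b_j-|S_j|$ is at most the number of pairs with equal values, and therefore
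$$\E\,(b_j-|S_j|)\le \frac{b_j^2}{2N}\le \frac{b_jb_t}{2N}.$$
Thus $\E(\lambda-X)\le\lambda b_t/(2N)$. We have $b_t/N=\lambda k/(t-k+1)$. By Markov's inequality, the probability that $X<(1-\eta)\lambda$ is at most the first term of \eqref{eq:fail}.

Next fix $g\in G$. If $g_j\in g-S_{j-1}$ for some $j$, then $g$ has a representation of the required form. Let $Y_0=1$. For $j\ge1$, put
$$Y_j=\exp\Big(\frac1N\sum_{i=1}^j|S_{i-1}|\Big)$$
if $g_i\notin g-S_{i-1}$ for all $i\le j$, and put $Y_j=0$ otherwise. The set $S_{j-1}$ is determined by $g_1,\dots,g_{j-1}$. Hence, with $z=|S_{j-1}|/N$,
$$\E(Y_j\mid g_1,\dots,g_{j-1})=Y_{j-1}(1-z)e^{z}\le Y_{j-1}.$$
It follows that $\E\,Y_t\le1$. If $g$ has no representation and $X\ge(1-\eta)\lambda$, then $Y_t\ge e^{(1-\eta)\lambda}$. This event has probability at most $e^{-(1-\eta)\lambda}$. Summing over $g$ gives the second term of \eqref{eq:fail}.
\end{proof}

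\begin{prop}\label{prop:3.5}
Fix $u$ and let $h$ be large. Suppose that $N=|G|$ satisfies
\begin{equation}\label{eq:range}
h(\ln h)^2\le N^{1/h}\le h(\ln h)^3 .
\end{equation}
Then $G$ has an $h$-seed of length $t\ge h$ with
$$\frac{(ut)^h}{h!\,N}\le(1+\epsilon_h)\,u\,h\ln h,$$
where $\epsilon_h$ depends only on $h$ and $u$.
\end{prop}

\begin{proof}
By \eqref{eq:range}, $\ln N=(1+\epsilon_h)h\ln h$. Put $\eta=(\ln h)^{-1/2}$, and let $t$ be the least integer such that
$$\lambda=\binom th\frac{u^{h-1}}{N}\ge(1+2\eta)\ln N .$$
From $N\le\binom thu^h\le(eut/h)^h$ we get $t\ge h^2(\ln h)^2/(eu)$. Since $\binom th/\binom{t-1}h=t/(t-h)$, the minimality of $t$ gives $\lambda=(1+\epsilon_h)h\ln h$.

Apply Lemma \ref{lem:3.4} with $k=h$. The first term of \eqref{eq:fail} is $O(u/(\eta\ln h))$, and the second is at most $N^{-\eta/2}$. Both tend to $0$, so a seed exists. Finally, $\binom th\ge(1-h^2/t)\,t^h/h!$, and hence $(ut)^h/(h!\,N)\le(1+\epsilon_h)u\lambda$.
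\end{proof}

Putting the two layers together gives bases of cyclic groups.

\begin{prop}\label{prop:3.6}
Let $u\in\{1,2\}$ and let $h$ be large. There is a constant $0<\rho\le(1+\epsilon_h)\,u\,h\ln h$ with the following property. For every large real $d$, there are an integer $W$ and a set $C\subseteq\Z/W\Z$ such that
$$W\sim\frac{d^h}{\rho\,h!},\qquad |C|\le(1+o(1))\,d,$$
and every element of $\Z/W\Z$ is a sum of exactly $h$ elements of $C$. If $u=2$, then $C=-C$.
\end{prop}

\begin{proof}
We work in setting (a) if $u=1$ and in setting (b) if $u=2$. Choose a prime $N$ satisfying \eqref{eq:range}. Take an $h$-seed $g_1,\dots,g_t$ in $\Z/N\Z$ from Proposition \ref{prop:3.5}, and put $\rho=(ut)^h/(h!\,N)$.

Let $y=d/(ut)$ and $W=Np_1(y)\cdots p_h(y)$. For large $d$, these primes are distinct, so
$$\Z/W\Z\cong\Z/N\Z\times\prod_{j=1}^h\Z/p_j\Z,\qquad W\sim Ny^h=\frac{d^h}{\rho\,h!}.$$
Take $C=\bigcup_i\,(Ug_i)\times B_i(y)$, and apply Proposition \ref{prop:3.3} and Lemma \ref{lem:3.1}.
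\end{proof}

\subsection{The proof of Theorem \ref{thm:1.1}}
\begin{proof}
The lower bound is \eqref{eq:count}. For the upper bound, we use Proposition \ref{prop:3.6} with $u=1$ and with $h-1$ in place of $h$. Its constant satisfies $\rho\le(1+\epsilon_h)h\ln h$. Given a large $n$, define $z>0$ by
$$z^h=\frac{\rho\,(h-1)!}{(h-1)^{h-1}}\,n,$$
and take $d=(h-1)z$. We obtain an integer $W\sim n/z$ and a set $A_0\subseteq[0,W)$ of at most $(1+o(1))(h-1)z$ integers, whose sums of $h-1$ terms meet every residue class modulo $W$.

Let $A_1$ be the set of positive multiples of $W$ up to $n$, so that $|A_1|\sim z$. Suppose that $(h-1)W\le x\le n$. Choose a sum $\sigma$ of $h-1$ elements of $A_0$ with $\sigma\equiv x\pmod W$. Then $0\le\sigma<(h-1)W$, and so $x-\sigma\in A_1$.

For the smaller integers, put $m=\lceil(hW)^{1/h}\rceil$ and
$$A_2=\{a\,m^i:\ 1\le a<m,\ 0\le i<h\}.$$
By expansion in base $m$, every integer in $[0,hW)$ is a sum of at most $h$ elements of $A_2$. Since $W$ has order $z^{h-1}$, we have $|A_2|=o(z)$.

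Therefore $A_0\cup A_1\cup A_2$ is a basis of order $h$ for $[0,n]$, and $F_h(n)\le(1+o(1))hz$. The theorem follows from
$$(hz)^h=\Big(\frac{h}{h-1}\Big)^{h-1}\rho\,h!\,n\le e\rho\,h!\,n .\qedhere$$
\end{proof}

\subsection{The proof of Theorem \ref{thm:1.4}}
\begin{proof}
Fix $0<\delta<1$, and apply Proposition \ref{prop:3.6} with $(1-\delta)d$ in place of $d$. For large $d$, the Cayley graph of $\Z/W\Z$ with respect to $C\setminus\{0\}$ has degree at most $d$ and diameter at most $h$. It is undirected if $u=2$. Its order is asymptotic to $(1-\delta)^hd^h/(\rho\,h!)$. Now let $\delta\to0$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:1.5}}
\begin{proof}
We work in setting (c), with $u=q-1$. Let $\rho=(1+\epsilon_h)(q-1)h\ln h$ be the upper bound in Proposition \ref{prop:3.5}. If $\ln h\ge q$, then \eqref{eq:range} holds for $N=q^{r_0}$ for $h$ consecutive values of $r_0$. For each of them, fix an $h$-seed in $\F_q^{r_0}$ given by that proposition.

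Every large integer $r$ can be written as $r=r_0+hm$ with one of these values $r_0$. Let $g_1,\dots,g_t$ be the corresponding seed. For large $r$ we have $q^m\ge t$, so we can choose distinct $\alpha_1,\dots,\alpha_t\in\F_{q^m}$. By Lemma \ref{lem:2.1}, the lines $B_i=\F_{q^m}\bv_i^{(h)}$ are $h$-spanning in $\F_{q^m}^h\cong\F_q^{hm}$.

The array \eqref{eq:array} is now a matrix over $\F_q$ with $r$ rows and $tq^m$ columns. By Lemma \ref{lem:3.1}, it has rank $r$ and defines a code of covering radius at most $h$. Moreover,
$$\frac{\big((q-1)\,tq^m\big)^h}{h!}\le\rho\,q^r .$$
A Hamming ball of radius $h$ in $\F_q^n$ has size asymptotic to $((q-1)n)^h/h!$. So these codes have density at most $(1+o(1))\rho$, which proves the first bound.

For an arbitrary large $n$, let $r$ be the largest integer with $\rho q^r\le((q-1)n)^h/h!$. The matrix above has at most $n$ columns, and we add zero columns until it has exactly $n$. Since $((q-1)n)^h/h!<\rho q^{r+1}$, the resulting code has density at most $(1+o(1))q\rho$.
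\end{proof}

\begin{rmk}
For fixed $h$, the seeds are finite objects and can be found by exhaustive search. The rest of each construction is explicit.
\end{rmk}

\section{The asymptotic bound for thin bases}\label{sec:4}

A union of bases for longer and longer intervals wastes a constant proportion of its elements. To avoid this, we build a sequence of blocks of slowly increasing size. A large integer is represented using the $s$ most recent blocks, and each block contributes a number of summands proportional to its size. A block must therefore be efficient for $s$ different orders. Proposition \ref{prop:3.3}(ii) provides this for the lower layer, and we now arrange it for the upper layer.

We work in setting (a). Fix a real number $\tau>1$ and an integer $s\ge2$; in this section $\epsilon_h$ may depend on both. Put
$$S=\sum_{i=0}^{s-1}\tau^{-i},\qquad w_i=\frac{\tau^{-i}}{S}\quad(0\le i<s).$$
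For large $h$, choose integers $k_0>k_1>\dots>k_{s-1}\ge2$ with
$$k_i=w_ih+O(1),\qquad \sum_{i=0}^{s-1}k_i=h-1,$$
where the implied constant depends only on $s$. Put $t=h^5$.

\begin{lemma}\label{lem:4.1}
Let $h$ be large. For every large integer $b$, there are positive integers $W_{b,0},\dots,W_{b,s-1}$ and a set $C_b\subseteq\Z/W_{b,0}\Z$ with the following properties:
\begin{itemize}
\item[(i)] $W_{b,i+1}$ divides $W_{b,i}$, and $\gcd(W_{b,0},W_{b',0})=1$ if $0<|b-b'|<s$;
\item[(ii)] every residue modulo $W_{b,i}$ is a sum of exactly $k_i$ elements of $C_b$;
\item[(iii)] $|C_b|\le(1+o(1))\,t\tau^b$ as $b\to\infty$;
\item[(iv)] $(1+o(1))\,h^{-3}\binom t{k_i}\tau^{bk_i}\le W_{b,i}\le(1+o(1))\,h^{-2}\binom t{k_i}\tau^{bk_i}$.
\end{itemize}
\end{lemma}

\begin{proof}
We first choose $s^2$ distinct primes $\ell_{a,i}$, for $a\in\Z/s\Z$ and $0\le i<s$, such that the products $N_{a,i}=\ell_{a,i}\ell_{a,i+1}\cdots\ell_{a,s-1}$ satisfy
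\begin{equation}\label{eq:Nai}
h^{-3}\binom t{k_i}\le N_{a,i}\le h^{-2}\binom t{k_i}.
\end{equation}
Put $N_{a,s}=1$, and proceed by decreasing induction on $i$. The prime $\ell_{a,i}$ has to lie in $[z,hz]$, where $z=h^{-3}\binom t{k_i}/N_{a,i+1}$. For $i=s-1$, it is clear that $z\ge1$. For $i<s-1$, we have
$$z\ge \frac1h\binom t{k_i}\Big/\binom t{k_{i+1}}\ge\frac{t-h}{h^2}\ge1 .$$
By Bertrand's postulate, $[z,hz]$ contains at least $\lfloor\log_2h\rfloor>s^2$ primes, so an unused one is available.

For each $a$, choose $g_{a,1},\dots,g_{a,t}\in\Z/N_{a,0}\Z$ independently and uniformly. Their reductions modulo $N_{a,i}$ are again independent and uniform. Apply Lemma \ref{lem:3.4} with $k=k_i$ and $\eta=1/2$. By \eqref{eq:Nai}, we have $h^2\le\lambda\le h^3$. So the reductions fail to form a $k_i$-seed with probability at most
$$\frac{h^4}{h^5-h}+h^{5h}e^{-h^2/2},$$
which is less than $1/s$ for large $h$. We may therefore fix the $g_{a,j}$ so that their reductions form a $k_i$-seed for every $i$.

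Now let $b$ be large and let $a=b\bmod s$. Use Proposition \ref{prop:3.3} with $k_0$ in place of $h$ and with $y=\tau^b$. Put
$$W_{b,i}=N_{a,i}\prod_{j=1}^{k_i}p_j(\tau^b),\qquad C_b=\bigcup_{j=1}^t\{g_{a,j}\}\times B_j(\tau^b).$$
For large $b$, the primes $p_j(\tau^b)$ lie in $(\tau^b,\tau^{b+1})$ and exceed all of the primes $\ell_{a',i}$. This proves (i), and lets us regard $C_b$ as a subset of $\Z/W_{b,0}\Z$. Item (ii) follows from Lemma \ref{lem:3.1}, applied to the reduction of $C_b$ modulo $W_{b,i}$. Items (iii) and (iv) follow from Proposition \ref{prop:3.3}(i), from \eqref{eq:Nai} and from $p_j(y)\sim y$.
\end{proof}

Define
$$X_b=\prod_{i=0}^{s-1}W_{b-i,i},\qquad Z=\prod_{i=0}^{s-1}h^{-3}\binom t{k_i}\tau^{-ik_i},\qquad \kappa=\frac{Zt}{3h^2\tau^h},\qquad Y_b=\kappa\tau^{bh}.$$
The factors of $X_b$ are pairwise coprime. By Lemma \ref{lem:4.1}(iv),
\begin{equation}\label{eq:Xb}
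X_b\ge(1+o(1))\,Z\tau^{b(h-1)}\qquad\text{and}\qquad X_b=O(\tau^{b(h-1)})
\end{equation}
as $b\to\infty$. In particular, $X_b\le Y_b$ for large $b$.

For each $\gamma\in C_b$, the Chinese remainder theorem gives an integer in $[Y_b,2Y_b)$ which is congruent to $\gamma$ modulo $W_{b,0}$ and is divisible by $W_{b-j,j}$ for all $1\le j<s$. Choose one such integer for each $\gamma$, and let $A_b$ be the resulting set. Let $P_b$ be the set of multiples of $X_b$ in $[Y_b,3hY_{b+1}]$. By Lemma \ref{lem:4.1}(iii) and \eqref{eq:Xb},
\begin{equation}\label{eq:sizes}
|A_b|\le(1+o(1))\,t\tau^b,\qquad |P_b|\le\frac{3hY_{b+1}}{X_b}\le(1+o(1))\,\frac{t\tau^b}{h}.
\end{equation}

\begin{prop}\label{prop:4.2}
Let $b$ be large. Every integer $x$ with $3hY_b\le x<3hY_{b+1}$ is a sum of $h$ elements of $P_b\cup A_b\cup A_{b-1}\cup\dots\cup A_{b-s+1}$.
\end{prop}

\begin{proof}
For $i=s-1,s-2,\dots,0$ in turn, choose $k_i$ elements of $A_{b-i}$ so that the sum of all elements chosen so far is congruent to $x$ modulo $W_{b-i,i}$. This is possible by Lemma \ref{lem:4.1}(ii).

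Such a step preserves the congruences obtained earlier. Indeed, let $i<i'<s$ and put $j=i'-i$. Every element of $A_{b-i}$ is divisible by $W_{b-i',j}$. Since $j\le i'$, it is also divisible by $W_{b-i',i'}$.

At the end we have a sum $\sigma$ of $h-1$ elements with $\sigma\equiv x\pmod{X_b}$. Each summand is less than $2Y_b$, so $0\le\sigma<2hY_b$. Hence $x-\sigma\in P_b$.
\end{proof}

We can now prove the result on thin bases.

\begin{proof}[The proof of Theorem \ref{thm:1.3}]
In view of \eqref{eq:count2}, only the upper bound is needed. Let $A$ be the union of the sets $A_b\cup P_b$ over all large $b$, together with a sufficiently long initial interval of $\N$. By Proposition \ref{prop:4.2}, $A$ is a basis of order $h$ for $\N$.

Every element of $A_b\cup P_b$ is at least $Y_b$. So for $Y_b\le x<Y_{b+1}$, summing \eqref{eq:sizes} over the indices up to $b$ gives
$$A(x)\le(1+o(1))\Big(1+\frac1h\Big)\frac{t\tau^b}{1-\tau^{-1}} .$$
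Since $x^{1/h}\ge\kappa^{1/h}\tau^b$, we obtain
\begin{equation}\label{eq:beta}
\beta_h\le\Big(1+\frac1h\Big)\frac{t}{(1-\tau^{-1})\,\kappa^{1/h}} .
\end{equation}

It remains to estimate $\kappa$. As $t=h^5$, Stirling's formula gives $\binom t{k_i}=(et/k_i)^{k_i}h^{O(1)}$. Using $k_i=w_ih+O(1)$ and $\tau^{-i}/w_i=S$, we find
$$Z^{1/h}=(1+\epsilon_h)\prod_{i=0}^{s-1}\Big(\frac{et\,\tau^{-i}}{w_ih}\Big)^{w_i}=(1+\epsilon_h)\,\frac{etS}{h}.$$
Also $\kappa^{1/h}=(1+\epsilon_h)Z^{1/h}/\tau$ and $(1-\tau^{-1})S=1-\tau^{-s}$. Substituting into \eqref{eq:beta} yields
$$\limsup_{h\to\infty}\frac{e\,\beta_h}{h}\le\frac{\tau}{1-\tau^{-s}} .$$
The left side does not depend on $s$ or $\tau$. Letting $s\to\infty$ and then $\tau\to1$ completes the proof.
\end{proof}

\end{document}
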